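\documentclass[10pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\1}{\mathbf 1}
\newcommand{\I}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\err}{\mathfrak e}
\newcommand{\hH}{\widehat H}
\newcommand{\scp}[2]{\langle #1,#2\rangle}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cov}{Cov}

\title{\scshape Gumbel universality for the eigenbasis of generalized Wigner matrices under the optimal tail condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

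\begin{document}
\maketitle

\begin{abstract}
We prove that the largest entry of the whole eigenbasis of a real symmetric or complex Hermitian generalized Wigner matrix has Gumbel fluctuations. No smoothness or moment matching is assumed. The only condition on the tails is $\P(\sqrt N|h_{ij}|>x)=o(x^{-4})$, and we show that it is necessary when the entries are identically distributed. The extremal process is Poisson for every growing set of eigenvector entries, in every deterministic orthonormal basis. For subexponential entries we also find the probability that delocalization fails, with relative error $N^{-c}$, down to stretched exponential probabilities. The proof combines growing moments of the eigenvector moment flow with a sign symmetry of Gaussian divisible matrices, and it does not use eigenvalue rigidity for the matrix under study.
\end{abstract}

\tableofcontents

\section{Introduction}

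An eigenvector of a large random Hamiltonian is delocalized when no site carries an appreciable share of its mass. Wigner matrices are the basic model in which this happens, and the most direct measure of it is the size of the largest eigenvector entry.

For the Gaussian Orthogonal Ensemble (GOE), the normalized eigenvectors $u_1,\dots,u_N$ form a Haar distributed basis, and Jiang \cite{Jiang} proved that
\begin{equation}\label{e:jiang}
\P\Big(N\max_k\|u_k\|_\infty^2-4\log N+\log\log N+\log(2\pi)\le 2y\Big)\longrightarrow e^{-e^{-y}}.
\end{equation}
Benigni and Lopatto \cite{BL22} showed that $N\max_k\|u_k\|_\infty^2=O(\log N)$ for generalized Wigner matrices with subexponential entries. They obtained the upper bound $(4+\eps)\log N$ when the entries have smooth densities, and raised the question of the universality of \eqref{e:jiang}. For real symmetric matrices, \eqref{e:jiang} has so far been proved only when four moments match those of the GOE \cite{Osman}. This excludes, for example, random sign matrices. We prove \eqref{e:jiang} in general, and determine exactly how heavy the tails of the entries may be.

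\subsection{Main results}

We write $\beta=1$, $\F=\R$ in the real symmetric case and $\beta=2$, $\F=\mathbb C$ in the complex Hermitian case. The covariance of a complex random variable means that of its real and imaginary parts.

\begin{defn}\label{d:wigner}
A generalized Wigner matrix is an $N\times N$ real symmetric or complex Hermitian matrix $H$ whose entries $(h_{ij})_{i\le j}$ are independent and centered, and satisfy
\[
\sum_i\E|h_{ij}|^2=1,\qquad \frac cN\le\E|h_{ij}|^2\le\frac CN,\qquad \P\big(\sqrt N|h_{ij}|>x\big)\le Cx^{-4}\quad(x>0)
\]
for some constants $c,C>0$. If $\beta=2$, we also require $\Cov h_{ij}\ge (c/N)I_2$ for $i\ne j$.
\end{defn}

Let $\lambda_1\le\dots\le\lambda_N$ be the eigenvalues of $H$, and let $u_1,\dots,u_N$ be any measurable choice of corresponding orthonormal eigenvectors. Fix a deterministic orthonormal basis $q_1,\dots,q_N$ of $\F^N$. For a nonempty deterministic set $S\subset\{1,\dots,N\}^2$, put
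\[
X_{ik}=N|\scp{q_i}{u_k}|^2,\qquad X_S=\max_{(i,k)\in S}X_{ik}.
\]
Let $Z$ be a standard Gaussian in $\F$, so that $\E|Z|^2=1$. Define
\[
\Phi(x)=\P(|Z|^2>x),\qquad \Psi_S(x)=1-(1-\Phi(x))^{|S|},\qquad b_n=\log n-\tfrac{2-\beta}{2}\log(\pi\log n).
\]
Thus $\Psi_S(x)$ is the value that $\P(X_S>x)$ would take for independent Gaussian entries. All constants below are uniform in the basis, in $S$, and in the indices.

Our first result is the Gumbel law.

\begin{thm}\label{t:gumbel}
For every generalized Wigner matrix there are $c,C>0$ such that
\begin{equation}\label{e:kolm}
\sup_{x\in\R}\big|\P(X_S>x)-\Psi_S(x)\big|\le CN^{-c}+\P\Big(\max_{i,j}|h_{ij}|>\tfrac1{100}\Big).
\end{equation}
Suppose in addition that
\begin{equation}\label{e:LY}
\lim_{x\to\infty}\ \sup_{N,i,j}\ x^4\,\P\big(\sqrt N|h_{ij}|>x\big)=0,
\end{equation}
and that $n=|S|\to\infty$. Then the points $\frac\beta2X_{ik}-b_n$, $(i,k)\in S$, converge in distribution to a Poisson process with intensity $e^{-y}\,dy$, and $\P(\frac\beta2X_S-b_n\le y)\to e^{-e^{-y}}$.
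\end{thm}

Taking the standard basis and $S=\{1,\dots,N\}^2$ gives \eqref{e:jiang}. Other choices of $S$ give the Gumbel law for one eigenvector of any index, or for one row of the eigenbasis. Our second result shows that \eqref{e:LY} cannot be weakened.

\begin{thm}\label{t:iff}
Let $\zeta$ be an $\F$-valued random variable with mean zero and variance one, not supported on a line if $\beta=2$. Let $\zeta'$ be real with mean zero and variance one, and assume that either $\zeta'$ has the law of $\zeta$ or $x^4\P(|\zeta'|>x)\to0$. Let the entries of $\sqrt NH$ above and on the diagonal be independent copies of $\zeta$ and $\zeta'$, respectively. The following are equivalent.
\begin{enumerate}
\item[(a)] $x^4\,\P(|\zeta|>x)\to0$ as $x\to\infty$.
\item[(b)] $\frac\beta2N\max_k\|u_k\|_\infty^2-b_{N^2}$ converges in distribution to the Gumbel law.
\item[(c)] $\P(N\max_k\|u_k\|_\infty^2\le N^{1/10})\to1$.
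\end{enumerate}
\end{thm}

Our third result gives sharp asymptotics for the probability that delocalization fails.

\begin{thm}\label{t:tails}
Let $H$ be a generalized Wigner matrix and put $\kappa_N=\P(\max_{i,j}|h_{ij}|>N^{-1/1000})$. There is $c>0$ such that, uniformly in $0\le x\le N^c$,
\begin{equation}\label{e:tailmax}
\P(X_S>x)=\big(1+O(N^{-c})\big)\Psi_S(x)+O(\kappa_N).
\end{equation}
For each $m\ge1$ there is $c=c(m)>0$ such that, for distinct pairs $(i_a,k_a)$ and $0\le x_a\le N^c$,
\begin{equation}\label{e:tailjoint}
\P\big(X_{i_ak_a}>x_a\text{ for }1\le a\le m\big)=\big(1+O_m(N^{-c})\big)\prod_{a=1}^m\Phi(x_a)+O(\kappa_N).
\end{equation}
\end{thm}

If the variables $\sqrt Nh_{ij}$ are uniformly subexponential, then $\kappa_N\le\exp(-N^{c'})$, and the term $O(\kappa_N)$ can be dropped after decreasing $c$. If they only have uniformly bounded moments of every order, it can be dropped for thresholds of size $O(\log N)$. In either case, for $\beta=1$ and fixed $\eps>0$,
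\[
\P\bigg(\max_k\|u_k\|_\infty>\sqrt{\frac{(4+\eps)\log N}{N}}\bigg)=(1+o(1))\sqrt{\frac{2}{\pi(4+\eps)\log N}}\;N^{-\eps/2}.
\]
The exponent $c$ that we obtain is very small, and we do not determine its best value. It cannot reach $1/2$, since for the GOE the variable $X_{ik}/N$ has a Beta law.

\subsection{Background}

Delocalization with polylogarithmic losses goes back to Erd\H os, Schlein and Yau \cite{ESY}. The order $\sqrt{\log N/N}$ was reached in the bulk by Vu and Wang \cite{VW}, under moment conditions by G\"otze, Naumov and Tikhomirov \cite{GNT}, and for generalized Wigner matrices with very high probability in \cite{BL22}. Asymptotic normality of finitely many entries was proved in \cite{KY13,TV,BY,MY,BL26}.

Three recent papers study the fluctuations of the largest entry. Bao, Bucht and Schnelli \cite{BBS} prove the Gumbel law for edge eigenvectors. Benigni and Lopatto \cite{BL26} prove the Gumbel law and the Poisson limit for one eigenvector of any index, for generalized Wigner matrices with subexponential entries. The closest work is that of Osman \cite{Osman}, on Wigner matrices with equal variances and moments of all orders. He proves the Gumbel law for one eigenvector at fixed energy, and for the whole eigenbasis when the matrix is complex, or is real and matches the GOE to fourth order. He also bounds probabilities of order $N^{-D}$, up to constants for spectral windows and up to powers of $\log N$ for a fixed index.

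We go beyond these results in three ways.
\begin{itemize}
\item \emph{The whole eigenbasis.} Theorem~\ref{t:gumbel} removes the four moment condition of \cite{Osman} and the smoothness condition of \cite[Theorem 1.4]{BL22}. It allows a variance profile and any basis.
\item \emph{The optimal tail condition.} Moments of all orders are replaced by \eqref{e:LY}, which is necessary by Theorem~\ref{t:iff}. This is the condition that Lee and Yin \cite{LY} showed to be equivalent to the Tracy--Widom law for the largest eigenvalue.
\item \emph{Sharp tails.} Theorem~\ref{t:tails} gives asymptotics with a polynomial relative error, at every index, for thresholds up to a power of $N$.
\end{itemize}

\subsection{Proof strategy}

We follow the three steps of the dynamical approach.

\paragraph{Step 1: Truncation and a semicircle law.} As in \cite{LY}, we condition on the few large entries. They form a matrix $B$ of small rank and small norm. We match the remaining entries to a matrix with a Gaussian component of variance $t=N^{-1/1000}$. Because $t$ is so large, a semicircle law on an almost macroscopic scale suffices.

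\paragraph{Step 2: Relaxation.} Let $v_j$ be the eigenvectors of a matrix and $u_k$ those obtained after adding Gaussian noise. The law of the perturbed matrix is invariant under $v_j\mapsto\pm v_j$. Hence $\scp q{u_k}$ has the law of the random sign sum $\sum_j\pm\scp q{v_j}\scp{v_j}{u_k}$, which is Gaussian far into its tails once its variance is known. Finding the variance is a problem of quantum unique ergodicity (compare \cite{BYY}). We solve it using only an \emph{upper} bound on high moments, applied to a random test vector. That bound comes from the eigenvector moment flow of \cite{BY}, through a quantitative version of the argument of \cite[Section 3]{BL22}.

\paragraph{Step 3: Regularization and comparison.} We regularize eigenvector entries by resolvent integrals, as in \cite{KY13,BL22}, and smooth maxima by free energies, as in \cite{LLM}. Small probabilities are compared by the iteration of Erd\H os and Xu \cite{EX}. This iteration was first used for the present problem in \cite{Osman}, together with inclusion--exclusion and the observation that clusters of eigenvalues are negligible relative to the tail probability. We use these ideas too. To avoid rigidity, we express an event about the $k$th eigenvector as a maximum over energies of a minimum of smooth functions. The comparison then needs only upper bounds on the resolvent, which it supplies itself by a bootstrap in the spirit of \cite{KY17}. Level repulsion comes from a short Minami type argument.

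\subsection{Outline of the paper}

Section~\ref{s:prelim} sets up the truncation and states the a priori estimates. Section~\ref{s:dbm} treats the Gaussian divisible matrix. Section~\ref{s:reg} contains the regularization and the comparison, and Section~\ref{s:main} proves the main results. Appendix~\ref{a:lr} proves level repulsion, and Appendix~\ref{a:prelim} proves the a priori estimates.

\section{Preliminaries}\label{s:prelim}

Throughout, $N$ is large and
\[
\tau=10^{-3},\qquad t=N^{-\tau},\qquad \eta_0=t^4,\qquad \delta=10^{-7}.
\]
Constants may depend on those in Definition~\ref{d:wigner} and on parameters declared fixed. The symbol $\err$ denotes a quantity bounded by $\exp(-N^c)$ for some constant $c>0$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $\err$. We freely intersect polynomially many such events. We write $e_a$ for the standard basis vectors, $Z_1,Z_2,\dots$ for independent copies of $Z$, and $\chi_p=|Z_1|^2+\dots+|Z_p|^2$.

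\subsection{Truncation}

Let $B=(h_{ij}\1_{|h_{ij}|>t})$. Let $J$ be the set of indices of its nonzero rows, and $P_J$ the corresponding coordinate projection. We call $B$ \emph{admissible} if it has at most $N^{5\tau}$ nonzero entries and $\|B\|\le1/100$. We call a unit vector $q$ \emph{typical} if $\|P_Jq\|\le N^{-1/4}$.

Each entry of $B$ is nonzero with probability at most $CN^{-2+4\tau}$. So $B$ has at most $CN^{4\tau}$ nonzero entries on average, and $\E\|P_Jq\|^2\le CN^{-1+4\tau}$. With probability $1-O(N^{-1+8\tau})$ no row has two nonzero entries, and then $\|B\|=\max|B_{ij}|$. Therefore, for deterministic $q$,
\begin{equation}\label{e:admissible}
\P(B\text{ not admissible})\le\P\Big(\max_{i,j}|h_{ij}|>\tfrac1{100}\Big)+Ct,\qquad \P(q\text{ not typical})\le CN^{-1/2+4\tau}.
\end{equation}

\emph{Except in Sections~\ref{s:gumbel} and~\ref{s:iff}, $B$ is a fixed admissible matrix, and all estimates are uniform in $B$.} Let $\hat h_{ij}$ have the law of $h_{ij}$ conditioned on $|h_{ij}|\le t$. Given $B$, the matrix $H$ has the law of
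\[
\hH=B+W,\qquad w_{ij}=\hat h_{ij}\1_{B_{ij}=0},
\]
with independent entries. Integrating the tail bound in Definition~\ref{d:wigner} gives
\begin{equation}\label{e:moments}
\begin{gathered}
|\E\hat h_{ij}|\le CN^{-2+3\tau},\qquad \|\Cov\hat h_{ij}-\Cov h_{ij}\|\le CN^{-2+2\tau},\\
\E|\hat h_{ij}|^3\le CN^{-3/2},\qquad \E|\hat h_{ij}|^4\le CN^{-2}\log N,\qquad \E|\hat h_{ij}|^5\le CtN^{-2}.
\end{gathered}
\end{equation}

\subsection{Dyson Brownian motion}

Let $\Xi(s)$ be the standard real symmetric or complex Hermitian Brownian motion, with $\E|\Xi_{ij}(s)|^2=s$ for $i\neq j$ and $\E\,\Xi_{ii}(s)^2=2s/\beta$. Moments of a complex variable mean joint moments of its real and imaginary parts. The lemmas in the rest of this section are proved in Appendix~\ref{a:prelim}.

\begin{lem}\label{l:match}
There is a matrix $W^\circ$, independent of $\Xi$ and with independent entries $|w^\circ_{ij}|\le N^{\tau-1/2}$, with the following property. The variables $w_{ij}^\circ+N^{-1/2}\Xi_{ij}(t)$ and $\hat h_{ij}$ have the same moments up to order three, and their fourth moments differ by $O(N^{-2}\sqrt t\log N)$.
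\end{lem}

For $0\le s\le t$ we define
\[
H_s=B+W^\circ+N^{-1/2}\Xi(s),\qquad G_s(z)=(H_s-z)^{-1},\qquad m_s(z)=N^{-1}\Tr G_s(z).
\]
We write $\lambda_k(s)$ and $u_k(s)$ for the eigenvalues and eigenvectors of $H_s$, and $\mathcal F_s$ for the natural filtration. Almost surely the spectrum is simple for all $s>0$.

\subsection{Semicircle law}

Let $\mathcal D=\{E+\I\eta:|E|\le5,\ \eta_0\le\eta\le5\}$. For a small constant $c_0>0$, let $\mathcal L$ be the event that for all $s\in[0,t]$ and all $k$,
\begin{equation}\label{e:L}
\|H_s\|\le3,\qquad \sup_{\Im z\ge\eta_0}|m_s(z)|\le2,\qquad \Im m_s(\lambda_k(s)+\I\eta_0)\ge c_0t^2.
\end{equation}
This event depends only on the eigenvalues.

\begin{lem}\label{l:sc}
The event $\mathcal L$ holds w.o.p. For each deterministic unit vector $q$, w.o.p., for all $s\in[0,t]$ and $z\in\mathcal D$,
\begin{align}
\Im\scp q{G_s(z)q}&\le1.03\,\Im m_s(z)+N^{-3/10},\label{e:scall}\\
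|\scp q{G_s(z)q}-m_s(z)|&\le N^{-3/10}\qquad\text{if }\|P_Jq\|\le2N^{-1/4}.\label{e:sctyp}
\end{align}
\end{lem}

To move such bounds forward in time we use the random characteristics of von Soosten and Warzel \cite{SW}.

\begin{lem}\label{l:char}
Let $s_0\in[0,t]$ and condition on $\mathcal F_{s_0}$. Let $y$ be a fixed vector with $\|y\|\le2$, and let $\eta_*\in[N^{-1},1]$ and $u\ge1$. With probability at least $1-N^Ce^{-cu^2}$ the following holds for all $s\in[s_0,t]$ and all $z$ with $|z|\le10$ and $\Im z\ge\eta_*$. The solution of $\dot z_r=-m_r(z_r)$ with $z_s=z$ satisfies, for all $r\in[s_0,s]$,
\[
|m_r(z_r)-m_s(z)|\le\frac{Cu}{N\eta_*},\qquad |\scp y{G_r(z_r)y}-\scp y{G_s(z)y}|\le\frac{Cu}{\sqrt N\eta_*^3}.
\]
\end{lem}

\begin{lem}\label{l:density}
Fix $\eps>0$. W.o.p., for all $s\in[t/2,t]$, every closed interval of length $1/N$ contains at most $N^\eps$ eigenvalues of $H_s$.
\end{lem}

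\section{Relaxation by Dyson Brownian motion}\label{s:dbm}

The main result of this section is Proposition~\ref{p:gauss}. It says that eigenvector entries of $H_t$ are close to independent Gaussians, independent of the eigenvalues, outside an event of probability $\err$.

\subsection{Eigenvector moment flow}

Fix $s_0>0$ and condition on $\mathcal F_{s_0}$. Let $y\in\F^N$ be a fixed vector, and let $\boldsymbol\lambda$ be the eigenvalue path on $[s_0,t]$. For a configuration $\xi\in\mathbb Z_{\ge0}^N$ with $|\xi|=\sum_k\xi_k$ particles, set
\[
f_s(\xi)=\E\bigg[\prod_k\frac{(N|\scp y{u_k(s)}|^2)^{\xi_k}}{\E|Z|^{2\xi_k}}\ \bigg|\ \boldsymbol\lambda\bigg].
\]
Let $\xi^{kl}$ be obtained from $\xi$ by moving one particle from $k$ to $l$. Bourgade and Yau \cite[Theorem 3.1]{BY} proved that, in our normalization of time,
\begin{equation}\label{e:emf}
\partial_sf_s(\xi)=\sum_{k\ne l}\xi_k\Big(1+\frac2\beta\xi_l\Big)\frac{f_s(\xi^{kl})-f_s(\xi)}{N(\lambda_k(s)-\lambda_l(s))^2}.
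\end{equation}

\subsection{Eigenvector moments of Gaussian divisible ensembles}

Put $n_*=\lfloor t^{-1/3}\rfloor$.

\begin{prop}\label{p:moments}
Let $s_0\in\{t/3,2t/3\}$ and $s_1=s_0+t/3$, and condition on $\mathcal F_{s_0}$. Suppose that $\|y\|\le2$, $\sigma\ge1$, and
\begin{equation}\label{e:hyp}
\Im\scp y{G_{s_0}(z)y}\le\sigma\Im m_{s_0}(z)+N^{-1/4}\qquad\text{for all }z\in\mathcal D.
\end{equation}
Then for every $n\le n_*$, every index set $K$, and every event $\mathcal A\subset\mathcal L$ determined by $\boldsymbol\lambda$,
\[
\E\bigg[\1_{\mathcal A}\Big(\sum_{k\in K}N|\scp y{u_k(s_1)}|^2\Big)^n\bigg]\le\big((1+t)\sigma\big)^n\,\E\big[\chi_{|K|}^n\big]\,\P(\mathcal A)+e^{-N^{1/8}}.
\]
\end{prop}

\begin{proof}
Let $\mathcal G$ be the event of Lemma~\ref{l:char} with $\eta_*=\eta_0$ and $u=N^{1/10}$. Then $\P(\mathcal G^c)\le e^{-N^{1/6}}$, and both errors in that lemma are at most $N^{-1/3}$. On $\mathcal L$, the characteristic ending at $z=\lambda_k(s)+\I\eta_0$ at time $s$ has speed at most $2$, so it starts in $\mathcal D$. By \eqref{e:hyp} and \eqref{e:L}, on $\mathcal G\cap\mathcal L$ we have
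\begin{equation}\label{e:alongflow}
\Im\scp y{G_s(z)y}\le\sigma(1+N^{-1/5})\Im m_s(z)
\end{equation}
for all such $z$ and all $s\in[s_0,t]$.

The paths with $\P(\mathcal G^c\mid\boldsymbol\lambda)>e^{-N^{1/7}}$ have probability at most $e^{-N^{1/7}}$. They contribute at most $(4N)^ne^{-N^{1/7}}\le e^{-N^{1/8}}$ to the expectation. Fix any other path in $\mathcal L$, and put
\[
F_n(s)=\max_{|\xi|=n}f_s(\xi),\qquad \theta=(1+t)\sigma,\qquad \Delta=t^{4/3}/3.
\]
We show by induction on $n\le n_*$ that $F_n(s)\le\theta^n$ for $s\in[s_0+n\Delta,t]$. Since $n_*\Delta\le t/3$, the proposition then follows from the multinomial formula. The case $n=0$ is trivial.

Let $\xi$ attain $F_n(s)$, choose $k$ with $\xi_k\ge1$, and let $z=\lambda_k(s)+\I\eta_0$. Put
\[
a_l=\frac1{N|\lambda_l(s)-z|^2},\qquad a=\sum_la_l=\frac{\Im m_s(z)}{\eta_0}\ge c_0t^{-2}.
\]
Every term of \eqref{e:emf} is nonpositive. Keeping only the jumps from $k$ to empty sites,
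\[
\partial_sf_s(\xi)\le\sum_{l:\,\xi_l=0}a_l\big(f_s(\xi^{kl})-F_n(s)\big).
\]
The occupied sites contribute at most $n/(N\eta_0^2)\le N^{-1/5}a$ to $a$. Next, $\E|Z|^2=1$ and
\[
\sum_la_lN|\scp y{u_l(s)}|^2=\eta_0^{-1}\Im\scp y{G_s(z)y}.
\]
Using \eqref{e:alongflow} on $\mathcal G$ and the bound $N|\scp y{u_l(s)}|^2\le4N$ on $\mathcal G^c$, we get
\[
\sum_{l:\,\xi_l=0}a_lf_s(\xi^{kl})\le\sigma(1+N^{-1/5})\,a\,F_{n-1}(s)+e^{-N^{1/8}}.
\]
The function $F_n$ is Lipschitz, and at almost every $s$ its derivative is $\partial_sf_s(\xi)$ for a maximizer $\xi$. Let $b=(1+t/2)\sigma\theta^{n-1}$. The induction hypothesis gives, for almost every $s\ge s_0+(n-1)\Delta$,
\[
F_n'\le a\big[-(1-N^{-1/5})F_n+(1+2N^{-1/5})\sigma\theta^{n-1}\big]\le-a(1-N^{-1/5})(F_n-b).
\]
So $(F_n-b)_+$ decays at rate at least $c_0t^{-2}/2$, starting from at most $(4N)^n$. After a further time $\Delta$ it is at most
\[
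(4N)^{n_*}\exp(-c_0t^{-2/3}/6)\le t/2\le\theta^n-b.
\]
This closes the induction.
\end{proof}

For the rest of this section write $v_j=u_j(2t/3)$ and $u_k=u_k(t)$.

\begin{cor}\label{c:deloc}
Fix $\eps>0$ and let $q$ be a deterministic unit vector. W.o.p., for all $j,k$,
\begin{equation}\label{e:deloc}
N|\scp q{v_j}|^2\le N^\eps,\qquad N|\scp q{u_k}|^2\le N^\eps,\qquad |\scp{v_j}{u_k}|^2\le N^{-1+9\tau}.
\end{equation}
Moreover, if $\mathcal A$ is determined by the eigenvalues of $H_t$ and $x\le10\log N$, then
\begin{equation}\label{e:crude}
\P\Big(\mathcal A,\ \sum_{k\in K}N|\scp q{u_k}|^2>x\Big)\le2\cdot16^{|K|}e^{-0.45\beta x}\,\P(\mathcal A)+\err.
\end{equation}
\end{cor}

\begin{proof}
By \eqref{e:scall}, w.o.p.\ \eqref{e:hyp} holds for $y=q$ with $\sigma=1.03$. If $\|H_{2t/3}\|\le3$, then $\Im m_{2t/3}\ge\eta_0/100$ on $\mathcal D$, so \eqref{e:hyp} holds at time $2t/3$ for $y=v_j$ with $\sigma=100t^{-8}$. Since $\E|Z|^{2n}\le(2n)^n$, Markov's inequality with $n$ a small power of $N$ gives \eqref{e:deloc}.

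For \eqref{e:crude} we may assume $x\ge0$. Let $\theta=0.45\beta$. Multiply the bound of Proposition~\ref{p:moments} by $\theta^n/n!$ and sum over $n\le n_*$. Then use
\[
\sum_{n\le n_*}\frac{(\theta x)^n}{n!}\ge\frac12e^{\theta x},\qquad \E e^{1.04\theta\chi_p}=0.064^{-\beta p/2}\le16^p.\qedhere
\]
\end{proof}

\subsection{Gaussian approximation}

We first turn the upper bound on moments into a two-sided estimate. For a unit vector $q$ define
\[
A^q=N\sum_j|\scp q{v_j}|^2\,v_jv_j^*.
\]

\begin{lem}\label{l:que}
Let $q$ be a deterministic unit vector with $\|P_Jq\|\le2N^{-1/4}$. W.o.p., for all $k,l$,
\[
|\scp{u_k}{A^qu_l}-\1_{k=l}|\le t^{1/7}.
\]
\end{lem}

\begin{proof}
Let $s_0=2t/3$. By \eqref{e:deloc} and \eqref{e:sctyp}, we may condition on a value of $\mathcal F_{s_0}$ for which $\|A^q-I\|\le t^{-1/50}$ and \eqref{e:sctyp} holds at time $s_0$. Let $A$ be either of the two matrices $I\pm t^{1/50}(A^q-I)$. Then $0\le A\le2$. Since $N^{-1}\Tr A^qG_{s_0}=\scp q{G_{s_0}q}$, we also have $|N^{-1}\Tr AG_{s_0}-m_{s_0}|\le N^{-3/10}$ on $\mathcal D$.

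Let $g$ be an independent standard Gaussian vector in $\F^N$ and put $y=N^{-1/2}A^{1/2}g$. The matrix $A^{1/2}G_{s_0}(z)A^{1/2}$ has norm at most $2/\eta_0$. By the Hanson--Wright inequality \cite[Theorem 6.2.1]{Ver} and a net in $\mathcal D$, outside an event of probability $e^{-N^{1/4}}$ we have $\|y\|\le2$ and \eqref{e:hyp} with $\sigma=1$.

Fix $k\ne l$, and let $\Sigma$ be the $2\times2$ matrix of the compression of $A$ to the span of $u_k,u_l$. Given $H_t$, the vector $\sqrt N(\scp{u_k}y,\scp{u_l}y)$ is Gaussian with covariance $\Sigma$. The $2n$th moment of its norm is therefore at least $\|\Sigma\|^n\E|Z|^{2n}$. Apply Proposition~\ref{p:moments} with $n=n_*$, conditionally on $g$. The exceptional values of $g$ contribute at most $1$, by the Cauchy--Schwarz inequality. Since $\E\chi_2^n\le(n+1)\E|Z|^{2n}$, we obtain
\[
\E\big[\1_{\mathcal L}\|\Sigma\|^n\big]\le(1+t)^n(n+1)+2\le N.
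\]
By Markov's inequality, $\|\Sigma\|\le1+t^{1/6}$ w.o.p. Using both signs, the compression of $A^q-I$ has norm at most $t^{1/6-1/50}\le t^{1/7}$.
\end{proof}

We use the following theorem of Zaitsev \cite[Theorem 1.1]{Zaitsev}, in the coupling form given by Strassen's theorem. Let $V$ be a sum of independent centered vectors in $\R^d$, each of norm at most $r$, and let $\lambda>0$. Then $V$ can be coupled with a centered Gaussian vector $V'$ of the same covariance so that
\begin{equation}\label{e:zaitsev}
\P(|V-V'|>\lambda)\le Cd^{5/2}\exp\big(-\lambda/(Cd^{5/2}r)\big),
\end{equation}
where $C$ is an absolute constant.

\begin{prop}\label{p:gauss}
Let $S$ be a set of $d\le t^{-1/100}$ pairs $(i,k)$ with $q_i$ typical. Let $\mathbf X=(X_{ik})_{(i,k)\in S}$ be computed for $H_t$, and let $\mathbf Y$ have independent coordinates with the law of $|Z|^2$. Put $\rho=t^{1/10}$. For a Borel set $U\subset\R^S$, let $U^\rho$ be its open $\rho$-neighborhood in the maximum norm. Then for every event $\mathcal A$ determined by the eigenvalues of $H_t$,
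\[
\P(\mathcal A,\ \mathbf X\in U)\le\P(\mathcal A)\,\P(\mathbf Y\in U^\rho)+\err,\qquad \P(\mathbf Y\in U)\le\P(\mathbf X\in U^\rho)+\err.
\]
\end{prop}

\begin{proof}
Let $\epsilon_j$ be independent and uniform on the unit sphere of $\F$, and put $D=\sum_j\epsilon_jv_jv_j^*$. The matrix $D$ commutes with $H_{2t/3}$, and the increment $H_t-H_{2t/3}$ is invariant under conjugation. Hence $DH_tD^*$ has the law of $H_t$. It has the same eigenvalues as $H_t$, and its eigenvectors are $Du_k$. We may therefore replace $\mathbf X$ by the squared moduli of
\[
V_{ik}=\sqrt N\scp{q_i}{Du_k}=\sum_j\epsilon_j\sqrt N\scp{q_i}{v_j}\scp{v_j}{u_k}.
\]
Condition on $H_{2t/3}$ and $H_t$. The vector $V\in\F^S$ is now a sum of independent centered vectors. By \eqref{e:deloc}, w.o.p.\ each of them has norm at most $N^{-0.49}$. The matrix $\Sigma=\E_\epsilon VV^*$ has entries
\[
\Sigma_{ik,i'l}=\Big\langle u_l,\Big(N\sum_j\scp{q_i}{v_j}\scp{v_j}{q_{i'}}\,v_jv_j^*\Big)u_k\Big\rangle,
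\]
and $\E_\epsilon VV^{T}=0$ if $\beta=2$. Apply Lemma~\ref{l:que} to $q_i$, and to $(q_i+\omega q_{i'})/\sqrt2$ for $i\neq i'$ and $\omega\in\F$ with $\omega^4=1$. By polarization, w.o.p.\ $\|\Sigma-I\|\le2dt^{1/7}\le t^{1/8}$.

On these events, \eqref{e:zaitsev} couples $V$ with a standard Gaussian vector $\mathbf Z\in\F^S$ so that $|V-\Sigma^{1/2}\mathbf Z|\le N^{-1/4}$ w.o.p. Also $|\mathbf Z|\le t^{-1/100}$ w.o.p. The squared moduli of the coordinates of $V$ and $\mathbf Z$ then differ by at most $Ct^{1/8-1/50}<\rho$. This proves both inequalities conditionally. The event $\mathcal A$ is determined by the conditioning, so taking expectations completes the proof.
\end{proof}

\section{Eigenvector regularization}\label{s:reg}

We now compare $\hH$ with $H_t$. We prove a general comparison principle, use it to bound the resolvent, and then apply it to regularized eigenvector entries.

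\subsection{Comparison of small probabilities}

Let $W'$ be the matrix $H_t-B$ conditioned on all its entries having modulus at most $t$. Its entries are independent, and the total variation distance between $B+W'$ and $H_t$ is $\err$. Number the positions $a\le b$ by $\gamma=1,\dots,N(N+1)/2$. Let $H^\gamma$ be $B$ plus the matrix that uses $W$ in the first $\gamma$ positions and $W'$ in the others. These matrices interpolate between $H^0=B+W'$ and $\hH$, and $\|H^\gamma\|\le N$.

Let $\eps_\gamma$ be the sum of the absolute differences between the moments of $w_{ab}$ and $w'_{ab}$ up to order four, plus $\E|w_{ab}|^5+\E|w'_{ab}|^5$. The positions with $B_{ab}\ne0$ contribute $O(N^{5\tau-1})$ in total. So Lemma~\ref{l:match} and \eqref{e:moments} give
\begin{equation}\label{e:mismatch}
\sum_\gamma\eps_\gamma\le t^{1/3}.
\end{equation}

Put $\Lambda=N^{100\delta}=t^{-1/100}$.

\begin{defn}\label{d:regular}
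A smooth real function $Y$ of a self-adjoint matrix is \emph{regular at $M$} if the following holds for every position $(a,b)$. At every matrix obtained from $M$ by changing the $(a,b)$ entry by at most $2t$, and the $(b,a)$ entry accordingly, the derivatives of $Y$ of orders $1$ to $5$ in the real and imaginary parts of this entry are bounded by $\Lambda$.
\end{defn}

\begin{prop}\label{p:compare}
Let $(Y_{\omega j})$ be a family of at most $N^{O(1)}$ smooth functions. Suppose that, uniformly in $\gamma$, w.o.p.\ all of them are regular at $H^\gamma$. Let $Y=\max_\omega\min_jY_{\omega j}$. Then for all $\gamma,\gamma'$,
\[
\P\big(Y(H^\gamma)\ge1\big)\le(1+t^{1/6})\,\P\big(Y(H^{\gamma'})\ge0\big)+\err.
\]
\end{prop}

\begin{proof}
With $\vartheta=(\log N)^2$, put
\[
\widetilde Y=\frac1\vartheta\log\sum_\omega\Big(\sum_je^{-\vartheta Y_{\omega j}}\Big)^{-1}.
\]
Then $|\widetilde Y-Y|\le1/4$. The derivatives of the logarithm of a sum of exponentials are joint cumulants under a probability measure, so their bounds do not depend on the number of terms. Applying this twice, wherever the derivatives of all the $Y_{\omega j}$ are bounded by $\Lambda$, the derivatives of $\widetilde Y$ of order $r\le5$ are bounded by $C(\vartheta\Lambda)^r$.

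Let $\psi:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$. Put $n=\lceil\Lambda\rceil$ and $\Delta=1/(4n)$. For $0\le\ell\le n$ define
\[
F_\ell=\psi\Big(\frac{\widetilde Y-3/4+2\ell\Delta}{\Delta}\Big),\qquad p_\ell=\max_\gamma\E F_\ell(H^\gamma).
\]
Then $\1_{Y\ge1}\le F_0$, and $F_\ell\le\1_{Y\ge0}$ for $\ell<n$.

Fix $\gamma$ and its position $(a,b)$. Let $Q(v)$ be $H^\gamma$ with $w_{ab}$ replaced by $v$. Then $H^\gamma=Q(w_{ab})$ and $H^{\gamma-1}=Q(w'_{ab})$, and $Q(0)$ is independent of $w_{ab}$ and $w'_{ab}$. Consider the event that the derivatives in $v$ of all $Y_{\omega j}(Q(v))$, of orders $1$ to $5$, are bounded by $\Lambda$ for $|v|\le t$. It depends only on $Q(0)$, and it holds w.o.p.\ because it follows from regularity at $H^\gamma$.

On this event the derivatives of $F_\ell(Q(v))$ up to order five are at most $\Lambda^{11}$. Moreover, $\widetilde Y(Q(v))$ varies by at most $C\vartheta\Lambda t\le\Delta$ over $|v|\le t$. So either $F_\ell(Q(v))=0$ for all such $v$, or $F_{\ell+1}(Q(v))=1$ for all such $v$. A Taylor expansion at $v=0$ now gives
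\[
|\E F_\ell(H^\gamma)-\E F_\ell(H^{\gamma-1})|\le C\Lambda^{11}\eps_\gamma\,\E F_{\ell+1}(H^\gamma)+\err.
\]
Summing and using \eqref{e:mismatch}, we find for $\ell<n$ that
\[
p_\ell\le\P\big(Y(H^{\gamma'})\ge0\big)+t^{1/5}p_{\ell+1}+\err.
\]
Iterate this inequality, and use $p_n\le1$ and $t^{n/5}=\err$.
\end{proof}

\subsection{Resolvent bounds}

Let $\mathcal V=\{e_1,\dots,e_N,q_1,\dots,q_N\}$. For a self-adjoint $M$ with resolvent $G$, put
\[
\Gamma(M,\eta)=\max_{x\in\mathcal V}\ \sup_{E\in\R}\ \Im\scp x{G(E+\I\eta)x}.
\]
The function $\eta\mapsto\eta\Gamma(M,\eta)$ is nondecreasing. We also use the grid $\mathbb G=N^{-3}\mathbb Z\cap[-2N,2N]$.

\begin{lem}\label{l:deriv}
Suppose that $\eta\in[N^{-2},1]$ and $\Gamma(M,\eta)\le N^{6\delta}$. For all $x,y\in\mathcal V$ and $E\in\R$, the function $\scp x{G(E+\I\eta)y}$ and its derivatives considered in Definition~\ref{d:regular} are $O(N^{42\delta})$ at all the matrices considered there.
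\end{lem}

\begin{proof}
The spectral measure of $M$ at $x$ gives mass at most $CrN^{6\delta}$ to any interval of length $r\ge\eta$. A dyadic decomposition gives $\scp x{|G|x}\le CN^{6\delta}\log N$. By the Cauchy--Schwarz inequality, $|\scp x{Gy}|\le N^{7\delta}/2$. Since $tN^{7\delta}\to0$, the resolvent identity shows that changing one entry by $2t$ keeps all these quantities below $N^{7\delta}$. A derivative of order $r$ is a bounded sum of products of $r+1$ of them.
\end{proof}

\begin{prop}\label{p:apriori}
Fix $\eps>0$. Uniformly in $\gamma$, we have $\Gamma(H^\gamma,1/N)\le N^\eps$ w.o.p.
\end{prop}

\begin{proof}
By Lemma~\ref{l:density} and \eqref{e:deloc}, for every fixed $\eps>0$, w.o.p.\ $\Gamma(H^0,\eta)\le N^\eps$ for all $\eta\ge1/N$. We show by induction on $j\le1/\delta$ that, for every fixed $\eps>0$ and uniformly in $\gamma$, $\Gamma(H^\gamma,N^{-j\delta})\le N^\eps$ w.o.p. The case $j=0$ is trivial.

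Assume the claim for $j$, and let $\eta=N^{-(j+1)\delta}$. By monotonicity, $\Gamma(H^\gamma,\eta)\le N^{2\delta}$ w.o.p. By Lemma~\ref{l:deriv}, the functions
\[
\Im\scp x{G(E+\I\eta)x}-N^{\eps/2},\qquad x\in\mathcal V,\ E\in\mathbb G,
\]
are regular at $H^\gamma$ w.o.p. Their maximum is negative at $H^0$ w.o.p. By Proposition~\ref{p:compare}, it is less than $1$ at $H^\gamma$ w.o.p. The resolvent is $N^2$-Lipschitz in $E$ and has norm at most $1/N$ for $|E|\ge2N$. So the claim holds for $j+1$.
\end{proof}

\subsection{Regularized eigenvector projections}

Put
\[
L=N^{\delta/100},\qquad \eta_1=N^{-1-\delta},\qquad \eta_2=N^{-1-5\delta}.
\]
A \emph{cluster} is a maximal interval of indices within which consecutive eigenvalues are at distance at most $\eta_1$. An index $k$ is \emph{isolated} if $\{k\}$ is a cluster. For an index set $K$ write $X_{iK}=\sum_{l\in K}X_{il}$.

Let $\Omega$ be the set of matrices $M$ with $\Gamma(M,1/N)\le N^{\delta/200}$. By Proposition~\ref{p:apriori}, each $H^\gamma$, and also $H_t$, lies in $\Omega$ w.o.p. For $M\in\Omega$ and every interval $I$ of length $1/N$ we have $\sum_{\lambda_l\in I}(1+X_{il})\le L$. It follows that every cluster has at most $L$ elements. It also follows that, if $E$ is at distance at least $d$ from the spectrum, then
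\begin{equation}\label{e:sum}
\sum_l\frac{1+X_{il}}{|\lambda_l-E|}\le CL\big(d^{-1}+N\log N\big).
\end{equation}

Fix $m$. A \emph{pattern} $\pi$ is a list of at most $m$ triples $(i,K,y)$, where $K$ is an interval of at most $L$ indices and $y\in\R$. We associate two events with it:
\begin{align*}
\mathcal E_\pi&=\{\text{for every triple, $K$ is a cluster and }X_{iK}>y\},\\
\mathcal E_\pi^+&=\{\text{for every triple, }\lambda_{\max K}-\lambda_{\min K}\le2|K|\eta_1\text{ and }X_{iK}>y-N^{-\delta}\}.
\end{align*}
We write $\P_M$ for probabilities computed for the random matrix $M$.

\begin{prop}\label{p:transfer}
For every family of at most $N^2$ patterns and all $M,M'\in\{\hH,H_t\}$,
\[
\P_M\Big(\bigcup_\pi\mathcal E_\pi\Big)\le(1+t^{1/6})\,\P_{M'}\Big(\bigcup_\pi\mathcal E_\pi^+\Big)+\err.
\]
\end{prop}

\begin{proof}
Let $\Theta_E(\lambda)=\frac12+\frac1\pi\arctan((E-\lambda)/\eta_2)$, so that $|\Theta_E(\lambda)-\1_{\lambda\le E}|\le\eta_2/|\lambda-E|$. Define
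\begin{align*}
\mathsf n(E)&=\sum_l\Theta_E(\lambda_l),\\
\mathsf g(E)&=\eta_2\Im\Tr G(E+\I\eta_2)=\sum_l\frac{\eta_2^2}{(\lambda_l-E)^2+\eta_2^2},\\
\mathsf v_i(E,E')&=\frac N\pi\int_E^{E'}\Im\scp{q_i}{G(x+\I\eta_2)q_i}\,dx=\sum_lX_{il}\big(\Theta_{E'}(\lambda_l)-\Theta_E(\lambda_l)\big).
\end{align*}
The first function counts eigenvalues, the second tests whether $E$ is far from the spectrum, and the third is the regularized projection.

Let $\omega$ consist of a pattern and, for each of its triples $(i,K,y)$, a pair $E<E'$ in $\mathbb G$ with $E'-E\le2|K|\eta_1$. Write $K=\{k,\dots,k'\}$. Let the $Y_{\omega j}$ be the following seven functions, for each triple:
\begin{gather*}
2-N^{6\delta}\mathsf g(E),\qquad 2-N^{6\delta}\mathsf g(E'),\qquad 2\pm4(\mathsf n(E)-k+1),\qquad 2\pm4(\mathsf n(E')-k'),\\
2+N^{2\delta}(\mathsf v_i(E,E')-y).
\end{gather*}
On $\Omega$ we have $\Gamma(\cdot,\eta_2)\le N^{6\delta}$. The derivative of $\mathsf n(E)$ in a self-adjoint direction $V$ is $-\pi^{-1}\Im\Tr(G(E+\I\eta_2)V)$. Also $N\eta_2\le1$ and $N(E'-E)\le1$. By Lemma~\ref{l:deriv}, all the $Y_{\omega j}$ are regular on $\Omega$. By Proposition~\ref{p:compare}, it remains to show that on $\Omega$,
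\[
\bigcup_\pi\mathcal E_\pi\subset\{Y\ge1\},\qquad \{Y\ge0\}\subset\bigcup_\pi\mathcal E^+_\pi.
\]

Suppose that $E$ and $E'$ are at distance at least $N^{-1-2\delta}/2$ from the spectrum. By \eqref{e:sum},
\begin{equation}\label{e:approx}
\big|\mathsf n(E)-\#\{l:\lambda_l\le E\}\big|\le N^{-2\delta},\qquad \Big|\mathsf v_i(E,E')-\sum_{E<\lambda_l\le E'}X_{il}\Big|\le N^{-2\delta},
\end{equation}
and the first bound also holds for $E'$.

If $\mathcal E_\pi$ holds, choose $E$ and $E'$ to be the grid points closest to $\lambda_k-\eta_1/2$ and $\lambda_{k'}+\eta_1/2$. They are at distance at least $\eta_1/3$ from the spectrum. By \eqref{e:sum}, $\mathsf g\le CLN^{-8\delta}$ at both points. Together with \eqref{e:approx}, this shows that all seven functions are at least $1$.

Conversely, suppose that all seven functions are nonnegative. Then $\mathsf g\le2N^{-6\delta}$ at $E$ and $E'$. Both points are therefore at distance at least $\eta_2N^{3\delta}/2=N^{-1-2\delta}/2$ from the spectrum, and \eqref{e:approx} applies. Eigenvalue counts are integers, so exactly $k-1$ eigenvalues lie below $E$ and exactly $k'$ lie below $E'$. Thus the eigenvalues in $[E,E']$ are those indexed by $K$, and $X_{iK}\ge y-3N^{-2\delta}$. Hence $\mathcal E_\pi^+$ holds.
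\end{proof}

To pass from clusters to single eigenvectors we need the following estimate, proved in Appendix~\ref{a:lr}.

\begin{prop}\label{p:lr}
Fix $\alpha\in(0,1)$. Uniformly in $k$ and $p\ge2$,
\[
\P_{H_t}\big(\lambda_{k+p-1}-\lambda_k\le N^{-1-\alpha}\big)\le N^{-\alpha(p-1)/2}+\err.
\]
\end{prop}

\begin{lem}\label{l:cluster}
For each $m$ there is $c>0$ with the following property. Let $(i_a,k_a)$, $a\le m$, be distinct pairs with $q_{i_a}$ typical, and let $0\le x_a\le N^c$. For $M\in\{\hH,H_t\}$,
\begin{equation}\label{e:noniso}
\P_M\big(X_{i_ak_a}>x_a\text{ for all }a,\text{ and some $k_a$ is not isolated}\big)\le N^{-\delta/8}\prod_a\Phi(x_a).
\end{equation}
Moreover, for all $i,k$, whether or not $q_i$ is typical, and for $0\le x\le10\log N$,
\begin{equation}\label{e:atyp}
\P_{\hH}(X_{ik}>x)\le Ce^{-0.45\beta x}.
\end{equation}
\end{lem}

\begin{proof}
We use the Gaussian tail bounds
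\begin{equation}\label{e:gtails}
\Phi(x)\ge\frac{e^{-\beta x/2}}{C(x+2)},\qquad \P(\chi_p>x-1)\le C(x+2)^pe^{-\beta x/2}\qquad(x\ge0).
\end{equation}
The second is Chernoff's bound with exponent $\frac\beta2(1-\frac1{x+2})$.

Work on $\Omega$. Let $K_a$ be the cluster containing $k_a$, and let $p=\max_a|K_a|$, so that $2\le p\le L$. For given $p$ there are at most $p^{2m}$ possibilities for $(K_a)$, and any two of these intervals are equal or disjoint. For each possibility, form the pattern with one triple $(i,K,y)$ for each distinct couple $(i,K)=(i_a,K_a)$, where $y$ is the sum of the corresponding $x_a$. Since the pairs $(i_a,k_a)$ are distinct, the event in \eqref{e:noniso} implies $\mathcal E_\pi$ for one of these patterns.

The sets $\{i\}\times K$ in a pattern are disjoint, and have at most $mL\le t^{-1/100}$ elements in total. Also $2L\eta_1\le N^{-1-\delta/2}$ and $N^{-\delta}+L\rho\le1$. Propositions~\ref{p:transfer}, \ref{p:gauss} and~\ref{p:lr}, followed by \eqref{e:gtails}, give
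\begin{align*}
\P_M(\mathcal E_\pi)&\le2N^{-\delta(p-1)/4}\prod_{(i,K,y)\in\pi}\P(\chi_p>y-1)+\err\\
&\le2N^{-\delta(p-1)/4}(CN^c)^{m(p+1)}\prod_a\Phi(x_a)+\err.
\end{align*}
Take $c\le\delta/(30m)$ and use $p+1\le3(p-1)$. The sum over all patterns is then at most $CN^{-0.15\delta}\prod_a\Phi(x_a)+\err$. The exponent in $\err$ does not depend on $c$, so this term is absorbed once $c$ is small. This proves \eqref{e:noniso}.

For \eqref{e:atyp}, sum over the at most $p$ possible clusters of size $p\le L$ containing $k$, and use \eqref{e:crude} in place of Proposition~\ref{p:gauss}. The result is at most
\[
C\sum_{p\ge1}p\,16^pN^{-\delta(p-1)/4}e^{-0.45\beta x}+\err\le Ce^{-0.45\beta x}.\qedhere
\]
\end{proof}

\section{Proofs of main results}\label{s:main}

\subsection{Proof of Theorem~\ref{t:tails}}

The matrix $B=0$ is admissible, every vector is typical for it, and $\P(B\ne0)=\kappa_N$. So Theorem~\ref{t:tails} follows from the next proposition.

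\begin{prop}\label{p:conditional}
Let $B$ be admissible, and suppose that all the vectors $q_i$ involved are typical. Then \eqref{e:tailmax} and \eqref{e:tailjoint} hold for $\hH$, without the term $O(\kappa_N)$.
\end{prop}

\begin{proof}
We use the elementary bound $|\log\Phi(x)-\log\Phi(x')|\le C|x-x'|^{1/2}$ for $|x-x'|\le1$.

We first consider $H_t$. By Proposition~\ref{p:gauss}, for $d\le\lceil\log N\rceil$ distinct pairs and thresholds in $[-1,N^c+1]$,
\begin{equation}\label{e:jointHt}
\P_{H_t}(X_{i_ak_a}>x_a\text{ for }a\le d)=\big(1+O(t^{1/25})\big)\prod_a\Phi(x_a).
\end{equation}
Here $\err$ was absorbed by taking $c$ small. Put $\mu_*=(\delta/20)\log N$, and suppose that $\mu=|S|\Phi(x)\le2\mu_*$. Apply the Bonferroni inequalities of order $d=\lceil\log N\rceil$, both to $H_t$ and to independent Gaussians. By \eqref{e:jointHt},
\begin{equation}\label{e:maxHt}
|\P_{H_t}(X_S>x)-\Psi_S(x)|\le Ct^{1/25}\mu e^\mu+C\mu^d/d!\le t^{1/30}\mu.
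\end{equation}

We now transfer these estimates. For \eqref{e:tailjoint}, let $\mathcal U(r)=\{X_{i_ak_a}>x_a+r\text{ for all }a\}$ and $\mu=\prod_a\Phi(x_a)$. For \eqref{e:tailmax}, let $\mathcal U(r)=\{X_S>x+r\}$ and $\mu=|S|\Phi(x)$, and assume for now that $\mu\le\mu_*$.

Let $r\in\{0,N^{-\delta}\}$. By \eqref{e:noniso}, with a union bound over $S$ in the second case, outside an event of probability $N^{-\delta/8}\mu$ the event $\mathcal U(r)$ is contained in a union of at most $N^2$ events $\mathcal E_\pi$ in which every $K$ is a singleton. The corresponding events $\mathcal E^+_\pi$ are contained in $\mathcal U(r-N^{-\delta})$. Proposition~\ref{p:transfer}, used in both directions, gives
\begin{align*}
\P_{\hH}(\mathcal U(0))&\le(1+t^{1/6})\,\P_{H_t}(\mathcal U(-N^{-\delta}))+2N^{-\delta/8}\mu,\\
\P_{H_t}(\mathcal U(N^{-\delta}))&\le(1+t^{1/6})\,\P_{\hH}(\mathcal U(0))+2N^{-\delta/8}\mu.
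\end{align*}
Shifting the thresholds by $N^{-\delta}$ changes the Gaussian probabilities by $O(N^{-\delta/2}\mu)$. So \eqref{e:jointHt} yields \eqref{e:tailjoint}, and \eqref{e:maxHt} yields
\[
\P_{\hH}(X_S>x)=\Psi_S(x)+O(N^{-\delta/8}\mu).
\]
Since $\Psi_S(x)\ge\mu/(1+\mu)$, this is \eqref{e:tailmax} when $\mu\le\mu_*$.

If $\mu>\mu_*$, choose $x_*>x$ with $|S|\Phi(x_*)=\mu_*$. Then $x_*=O(\log N)$, and both $\P_{\hH}(X_S>x_*)$ and $\Psi_S(x_*)$ are $1-O(N^{-\delta/20})$. By monotonicity the same holds at $x$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:gumbel}}\label{s:gumbel}

Now $B$ is random. Split $S=S'\cup S''$, where $S''$ consists of the pairs with $q_i$ not typical. Call $B$ \emph{good} if it is admissible and $|S''|\le N^{-2/5}n$, where $n=|S|$. By \eqref{e:admissible} and Markov's inequality,
\[
\P(B\text{ not good})\le\P\Big(\max_{i,j}|h_{ij}|>\tfrac1{100}\Big)+Ct.
\]
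Condition on a good $B$. Suppose that $0\le x\le10\log N$ and $n\Phi(x)\le\log N$. By \eqref{e:gtails}, $e^{-\beta x/2}\le C(\log N)^2/n$. So \eqref{e:atyp} and $n\le N^2$ give
\begin{equation}\label{e:negligible}
\P_{\hH}(X_{S''}>x)\le CN^{-2/5}n^{1/10}(\log N)^2\le N^{-1/6}.
\end{equation}
Also $|\Psi_S(x)-\Psi_{S'}(x)|\le|S''|\Phi(x)\le N^{-1/3}$. Proposition~\ref{p:conditional}, applied to $S'$, now gives $\P_{\hH}(X_S>x)=\Psi_S(x)+O(N^{-c})$ for these $x$. They form an interval, and $\Psi_S$ is within $1/N$ of $1$ at its left endpoint and within $1/N$ of $0$ at its right endpoint. By monotonicity the estimate holds for all $x$. This proves \eqref{e:kolm}.

Under \eqref{e:LY}, a union bound gives $\P(\max|h_{ij}|>1/100)\to0$. Put $x_n(y)=\frac2\beta(b_n+y)$, so that $n\Phi(x_n(y))\to e^{-y}$. The Gumbel limit follows from \eqref{e:kolm}.

For the Poisson limit, condition again on a good $B$. By \eqref{e:negligible}, for each fixed $y$ the points indexed by $S''$ all lie below $y$ with probability tending to one. By Proposition~\ref{p:conditional}, the $m$th factorial moment measure of the points indexed by $S'$ gives the set $\prod_a(y_a,\infty)$ the mass
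\[
(1+o(1))\,|S'|^m\prod_{a=1}^m\Phi(x_n(y_a))\longrightarrow\prod_{a=1}^me^{-y_a},
\]
uniformly in good $B$. By taking differences, the joint factorial moments of the counts in disjoint intervals converge to those of independent Poisson variables. This completes the proof. \qed

\subsection{Proof of Theorem~\ref{t:iff}}\label{s:iff}

Theorem~\ref{t:gumbel} shows that (a) implies (b), and clearly (b) implies (c). Assume (c). In this proof, ``with high probability'' means with probability tending to one. By the spectral theorem and (c), with high probability, for all $i,j$ and $R\ge0$,
\begin{equation}\label{e:row}
|h_{ij}|^2\le(H^2)_{ii}\le R^2+N^{-9/10}\sum_{|\lambda_k|>R}\lambda_k^2.
\end{equation}

First take $R=0$. By the law of large numbers, $\Tr H^2\le2N$ with high probability, so $\max|h_{ij}|^2\le2N^{1/10}$. By independence, $N^2\P(|\zeta|^2>2N^{11/10})\to0$. Hence $\P(|\zeta|>x)=o(x^{-40/11})$, and $\E|\zeta|^3<\infty$.

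Let $\widetilde H$ have zero diagonal, and let its other entries be the centered versions of $h_{ij}\1_{|h_{ij}|\le N^{-1/4}}$. Then
\[
\E\|H-\widetilde H\|_{\rm HS}^2\le1+N\,\E\big[|\zeta|^2\1_{|\zeta|>N^{1/4}}\big]\le CN^{3/4}.
\]
A Gaussian matrix with independent centered entries of variance at most $1/N$ has bounded expected norm. So \eqref{e:bvh} below, with $u=2\log N$, gives a constant $C_0$ such that $\|\widetilde H\|\le C_0$ with high probability. The Hoffman--Wielandt inequality then gives, with high probability,
\[
\sum_{|\lambda_k|>2C_0}\lambda_k^2\le4\|H-\widetilde H\|^2_{\rm HS}\le N^{4/5}.
\]
Now take $R=2C_0$ in \eqref{e:row}. We find that $\max|h_{ij}|\le2C_0+1$ with high probability. Therefore $N^2\P(|\zeta|>(2C_0+1)\sqrt N)\to0$, which is (a). \qed

\appendix

\section{Level repulsion estimates}\label{a:lr}

We adapt the proof of the Minami estimate \cite{Minami} given by Combes, Germinet and Klein \cite{CGK}. See \cite{APSSS} for its use with Gaussian perturbations. Applied to the whole Gaussian component, that argument loses a power of $t$, which we cannot afford. We apply it only to the last increment, of duration $1/N$, which involves few eigenvectors of the preceding matrix.

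\begin{proof}[Proof of Proposition~\ref{p:lr}]
Write $H_t=A+V$ with $A=H_{t-1/N}$, and put $L_0=N^{\alpha/30}$. By Lemma~\ref{l:density}, we may condition on an $A$ with at most $L_0$ eigenvalues in every interval of length $1/N$. By the invariance of $V$ and a shift, we may assume that $A=\operatorname{diag}(a_1,\dots,a_N)$, with the $a_j$ increasing and $a_k=0$. The entries of $V$ have variance of order $N^{-2}$, and the diagonal ones have density at most $N$. Put
\[
\ell=L_0^3/N,\qquad Q=|A|+\ell,\qquad T=\{j:|a_j|\le\ell\}.
\]
Then $|T|\le3L_0^4$ and $\Tr Q^{-1}\le CL_0N\log N$. Chevet's inequality \cite[Theorem 8.7.1]{Ver} gives
\[
\E\|Q^{-1/2}VQ^{-1/2}\|\le CN^{-1}\|Q^{-1/2}\|\,\|Q^{-1/2}\|_{\rm HS}\le C\sqrt{\log N}/L_0.
\]
This norm is a Lipschitz function of standard Gaussians, with constant $C/(N\ell)=CL_0^{-3}$. So the event $\mathcal G=\{\|Q^{-1/2}VQ^{-1/2}\|\le1/10\}$ holds w.o.p. It has two consequences.

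First, $A-Q/10\le H_t\le A+Q/10$ on $\mathcal G$. The maps $x\mapsto x\pm(|x|+\ell)/10$ are increasing, so $|\lambda_k|\le\ell/10$.

Second, let $u$ be a unit eigenvector of $H_t$ with eigenvalue $|\lambda|\le\ell/2$, and put $w=Q^{1/2}u$. Then
\[
Q^{-1}(A-\lambda)w=-Q^{-1/2}VQ^{-1/2}w.
\]
For $j\notin T$ we have $|a_j-\lambda|\ge(|a_j|+\ell)/4$. Hence $\|w_{T^c}\|\le\frac25\|w\|$ on $\mathcal G$, and
\[
2\ell\|u_{T^c}\|^2\le\|w_{T^c}\|^2\le\|w_T\|^2\le2\ell\|u_T\|^2.
\]
Thus $\|u_T\|^2\ge1/2$.

For $U\subset T$, let $H^U$ be the minor of $H_t$ with the indices in $U$ removed, and let $\mathcal G^U$ be the analogue of $\mathcal G$ for this minor. The bound $\|u_T\|^2\ge1/2$ also holds for $H^U$ on $\mathcal G^U$, and $\mathcal G^U\subset\mathcal G^{U\cup\{j\}}$. Fix an interval $I\subset[-\ell/2,\ell/2]$. Let $\mathcal N_p^U$ be the event that $\mathcal G^U$ holds and $H^U$ has at least $p$ eigenvalues in $I$. By interlacing, for $p\ge1$,
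\[
\1_{\mathcal N_p^U}\le2\sum_{j\in T\setminus U}\scp{e_j}{\1_I(H^U)e_j}\,\1_{\mathcal N_{p-1}^{U\cup\{j\}}}.
\]
The last indicator does not depend on $V_{jj}$. For any self-adjoint $M$, spectral averaging states that $\int_\R\scp{e_j}{\1_I(M+ve_je_j^*)e_j}\,dv\le|I|$ (see \cite{CGK}). Integrating over $V_{jj}$ and iterating, we obtain
\[
\P(\mathcal N_p^\emptyset)\le(6L_0^4N|I|)^p.
\]

Suppose that $\mathcal G$ holds and $\lambda_{k+p-1}-\lambda_k\le N^{-1-\alpha}$. Since $|\lambda_k|\le\ell/10$, these $p$ eigenvalues lie in one of at most $L_0^3N^\alpha$ fixed subintervals of $[-\ell/2,\ell/2]$ of length $2N^{-1-\alpha}$. For $p\ge2$, the probability of this is at most
\[
L_0^3N^\alpha(12L_0^4N^{-\alpha})^p\le(144L_0^{11}N^{-\alpha})^{p-1}\le N^{-\alpha(p-1)/2}.\qedhere
\]
\end{proof}

\section{Preliminary estimates}\label{a:prelim}

\begin{proof}[Proof of Lemma~\ref{l:match}]
Regard $\zeta=\sqrt N\hat h_{ij}$ as a vector in $\R^d$, with $d\in\{1,2\}$. We construct the law of $\zeta^\circ=\sqrt Nw^\circ_{ij}$. The three moment conditions prescribe its moments $a_\alpha$ for multi-indices $|\alpha|\le3$, and $a_\alpha=\E\zeta^\alpha+O(t)$.

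Let $w=\max(1,t|\zeta|)$, and define a measure $\mu$ by $\int f\,d\mu=\E[w^4f(\zeta/w)]$. It is supported in the ball of radius $1/t$ and has the same fourth moments as $\zeta$. For $|\alpha|\le3$, its moments $\mu_\alpha$ differ from those of $\zeta$ by at most $t\,\E|\zeta|^4\le Ct\log N$. Put $p=\sqrt t$. We claim that there is a positive measure $\nu$, supported in a ball of bounded radius, with moments
\[
\nu_\alpha=\frac{a_\alpha-(1-p)\mu_\alpha}p=\E\zeta^\alpha+O(\sqrt t\log N),\qquad|\alpha|\le3.
\]
Given the claim, the law $(1-p)\mu+p\nu$ has the prescribed moments, and its fourth moments differ from those of $\zeta$ by $O(\sqrt t\log N)$. Adding the Gaussian changes them by $O(t)$, which proves the lemma.

To prove the claim, normalize the mass and subtract the mean. We then need a bounded centered vector with a given covariance between $cI$ and $CI$ and a given bounded third moment tensor. Write the tensor as $\sum_{j=1}^4c_jv_j^{\otimes3}$, with fixed unit vectors $v_j$ and bounded $c_j$. Let $Y_j$ be independent centered two-point variables with variance $c/8$ and third moment $c_j$. The vector $\sum_jY_jv_j$ has the right third moments and covariance at most $(c/2)I$. Adding an independent bounded symmetric vector supplies the remaining covariance.
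\end{proof}

The proof of Lemma~\ref{l:sc} uses three published results.
\begin{enumerate}
\item[(i)] Let $M$ be a generalized Wigner matrix with entries $O(N^{-1/2})$, and let $m_{\rm sc}$ be the Stieltjes transform of the semicircle law. Fix $\eps,D>0$. For unit vectors $x,y$ and for $z=E+\I\eta$ with $|E|\le10$ and $N^{-1/2}\le\eta\le10$, with probability at least $1-N^{-D}$,
\[
|\scp x{(M-z)^{-1}y}-m_{\rm sc}(z)\scp xy|\le N^\eps(N\eta)^{-1/2},\qquad\|M\|\le2+N^{-2/3+\eps}.
\]
These are consequences of \cite[Theorem 2.12]{BEKYY} and \cite[Theorem 2.2]{EYY}.
\item[(ii)] Let $M$ be self-adjoint, with independent centered entries bounded by $r$ and of variance at most $C/N$. Let $M^{\rm G}$ be the Gaussian matrix with the same covariance. By \cite[Corollary 2.7]{BvH}, for $u\ge0$,
\begin{equation}\label{e:bvh}
\P\Big(\big|\|M\|-\E\|M^{\rm G}\|\big|>C\big(\sqrt{u/N}+r^{1/3}u^{2/3}+ru\big)\Big)\le Ne^{-u}.
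\end{equation}
\item[(iii)] Let $f$ be a real function of independent variables. Suppose that at every point the squared oscillations of $f$ in the individual variables sum to at most $v$. Then $\P(|f-\E f|>u)\le2e^{-u^2/(2v)}$, by \cite[Theorem 6.7]{BLM}.
\end{enumerate}

\begin{proof}[Proof of Lemma~\ref{l:sc}]
Let $W_s=H_s-B$ and $R_s(z)=(W_s-z)^{-1}$. Let $\mathsf m_s$ be the Stieltjes transform of the semicircle law of variance $\sigma_s^2=1-t+s$, so that $|\mathsf m_s|\le1.01$.

\emph{Step 1: the matrix $W_s$.} We claim that for deterministic unit vectors $x,y$, w.o.p.,
\begin{equation}\label{e:Ws}
\|W_s\|\le2\sigma_s+N^{-1/10},\qquad|\scp x{R_s(z)y}-\mathsf m_s(z)\scp xy|\le N^{-1/3},
\end{equation}
for all $s\in[0,t]$ and $z=E+\I\eta$ with $|E|\le5$ and $N^{-1/50}\le\eta\le5$. By a net argument, it suffices to prove this with half the errors for fixed $s$ and $z$.

Condition the entries of $\Xi(s)$ to have modulus at most $N^\tau$, which holds w.o.p. Subtract the mean of $W_s$, whose norm is $O(N^{-1+3\tau})$ by \eqref{e:moments}. This gives a matrix $M$ with independent centered entries bounded by $r=4N^{\tau-1/2}$.

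Regard the entry $(a,b)$ as a vector in $\R^d$, let $\Sigma_{ab}$ be its covariance, and put
\[
\widetilde\Sigma_{ab}=\Cov h_{ab}-\frac{t-s}{dN}I_d.
\]
Both matrices are comparable to $I_d/N$. They differ by $O(N^{-2+2\tau})$ if $a\neq b$. Let $\epsilon_{ab}$ be independent and uniform on $\{\pm1\}^d$. Let $M'$ and $\widetilde M$ have entries $\Sigma_{ab}^{1/2}\epsilon_{ab}$ and $\widetilde\Sigma_{ab}^{1/2}\epsilon_{ab}$. Then $\|M'-\widetilde M\|\le CN^{-1/2+2\tau}$, and $\widetilde M/\sigma_s$ is a generalized Wigner matrix to which (i) applies. Put $f(M)=\scp x{(M-z)^{-1}y}$. We conclude that
\[
\P(\|M'\|\le2\sigma_s+N^{-2/5})\ge\tfrac12,\qquad \E f(M')=\mathsf m_s(z)\scp xy+O(N^{-2/5}).
\]
The matrices $M$ and $M'$ have the same covariance. Applying \eqref{e:bvh} to both, with $u=N^{1/100}$, gives the first bound in \eqref{e:Ws}.

For the second, let $R$ be the resolvent at $z$ of any self-adjoint matrix, and write $R_{xa}=\scp x{Re_a}$ and $R_{ay}=\scp{e_a}{Ry}$. Put
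\[
p_{ab}=(|R_{xa}|+|R_{xb}|)(|R_{ay}|+|R_{by}|).
\]
Since $\sum_a|R_{xa}|^2$ and $\sum_a|R_{ay}|^2$ are at most $\eta^{-2}$, we have $\sum_{a,b}p_{ab}\le CN\eta^{-2}$ and $\sum_{a,b}p_{ab}^2\le CN\eta^{-4}$. Since $r/\eta\to0$, changing the $(a,b)$ entry by at most $2r$ changes $p_{ab}$ by at most a constant factor. The derivatives of $f$ of order $j\le3$ in this entry are bounded by $C\eta^{1-j}p_{ab}$.

Let $M^\theta$ take each entry independently from $M$ with probability $\theta$, and from $M'$ otherwise. The derivative of $\E f(M^\theta)$ in $\theta$ is the sum over $(a,b)$ of the effects of exchanging the two laws in that entry. Two moments match, and the third absolute moments are $O(r/N)$. Therefore
\[
\Big|\frac d{d\theta}\E f(M^\theta)\Big|\le\frac{Cr}{N\eta^2}\,\E\sum_{a,b}p_{ab}\le Cr\eta^{-4}\le N^{-2/5}.
\]
Finally, the oscillation of $f$ in the $(a,b)$ entry is at most
\[
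Cr\big(|R_{xa}||R_{by}|+|R_{xb}||R_{ay}|\big)+Cr^2\eta^{-1}p_{ab}.
\]
The squares of these bounds sum to at most $Cr^2\eta^{-4}+Cr^4N\eta^{-6}\le N^{-0.87}$. By (iii), $|f(M)-\E f(M)|\le N^{-2/5}$ w.o.p. This proves \eqref{e:Ws}.

\emph{Step 2: adding $B$.} Let $P$ be the orthogonal projection onto the span of $q$ and $(e_j)_{j\in J}$. Its rank is at most $N^{5\tau}+1$, so \eqref{e:Ws} gives $\|PR_sP-\mathsf m_sP\|\le N^{-0.32}$ w.o.p. Since $B=PBP$ and $\|B\|\le1/100$, the resolvent identity yields
\[
PG_sP=(I+PR_sPB)^{-1}PR_sP=\mathsf m_s(I+\mathsf m_sB)^{-1}P+O(N^{-0.32}).
\]
It follows that
\begin{align*}
\scp q{G_sq}&=\mathsf m_s+O(\|P_Jq\|^2+N^{-0.32}),\\
\Im\scp q{G_sq}&=\|(I+\mathsf m_sB)^{-1}q\|^2\,\Im\mathsf m_s+O(N^{-0.32}).
\end{align*}
Averaging the first estimate over $q=e_a$ gives $m_s=\mathsf m_s+O(N^{-0.32})$. Since $\|(I+\mathsf m_sB)^{-1}\|^2\le1.03$, we obtain \eqref{e:scall} and \eqref{e:sctyp}.

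It remains to verify \eqref{e:L}. Let $E=2\sigma_s+\eta_0$. By \eqref{e:Ws}, $E-W_s\ge\eta_0/2$, so
\[
\|R_s(E)-R_s(E+\I N^{-1/50})\|\le4N^{-1/50}\eta_0^{-2}\to0.
\]
Hence $\|P_J(E-W_s)^{-1}P_J\|\le2$, which implies $E-W_s\ge P_J/2\ge B$. Thus $H_s\le E$, and in the same way $H_s\ge-E$. For $|\lambda|\le2\sigma_s+\eta_0$, the explicit formula for $\mathsf m_s$ gives $\Im\mathsf m_s(\lambda+\I\eta_0)\ge c\sqrt{\eta_0}=ct^2$. This proves the first and third bounds in \eqref{e:L}. The second holds on $\mathcal D$ because $|\mathsf m_s|\le1.01$, and elsewhere because $\|H_s\|\le3$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:char}]
First fix a starting point $w$ at time $s_0$, and follow its characteristic $w_r$ until $\eta_r=\Im w_r$ reaches $\eta_*/2$. By It\^o's formula, with $G=G_r(w_r)$,
\[
dG=-N^{-1/2}\,G\,d\Xi\,G+\1_{\beta=1}N^{-1}G^3\,dr.
\]
The term $m_rG^2\,dr$ has canceled against the motion of $w_r$. For $N^{-1}\Tr G$, the drift is at most $\Im m_r/(N\eta_r^2)$, and the quadratic variation grows at rate at most $2\Im m_r/(N^2\eta_r^3)$. Since $d\eta_r=-\Im m_r\,dr$, their integrals are at most $C/(N\eta_*)$ and $C/(N\eta_*)^2$. For $\scp y{Gy}$, the corresponding bounds are $C/(N\eta_*^3)$ and $C/(N\eta_*^4)$. The exponential martingale inequality now gives the stated estimates along this characteristic, with probability at least $1-Ce^{-cu^2}$.

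Take a union bound over an $N^{-10}$-net of $\{|w|\le2N,\ \Im w\ge\eta_*\}$. Every characteristic $z_r$ in the statement starts in this set, because its speed is at most $1/\eta_*$. Let $w_r$ start from the nearest point of the net. By the Cauchy--Schwarz inequality,
\[
|m_r(z_r)-m_r(w_r)|\le\frac{|z_r-w_r|}2\Big(\frac{\Im m_r(z_r)}{\Im z_r}+\frac{\Im m_r(w_r)}{\Im w_r}\Big).
\]
Gr\"onwall's inequality then gives
\[
|z_r-w_r|\le N^{-10}\Big(\frac{\Im z_{s_0}\Im w_{s_0}}{\Im z_r\Im w_r}\Big)^{1/2}\le4N^{-8}.
\]
So $w_r$ is not stopped before time $s$, and $\|G_r(z_r)-G_r(w_r)\|\le CN^{-6}$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:density}]
We may assume $\eps<1$. Work on $\mathcal L$ and on the event of Lemma~\ref{l:char} with $s_0=0$, $\eta_*=N^{-1+\eps/2}$ and $u=N^{\eps/4}$. Suppose that $\Im m_s(E+\I\eta_*)>4$ for some $|E|\le4$ and $s\ge t/2$. Along the characteristic ending at this point we have $\Im m_r(z_r)\ge3$. Hence $\Im z_0\ge3t/2\ge\eta_0$ and $\Im m_0(z_0)\ge3$, which contradicts \eqref{e:L}. So $\Im m_s(E+\I\eta_*)\le4$, and the interval of length $1/N$ centered at $E$ contains at most $8N\eta_*\le N^\eps$ eigenvalues.
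\end{proof}

\end{document}
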